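# From Weak Hints to Exact Graph Matching: Amplification and a Search-to-Decision Reduction

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how much must be known about the hidden correspondence between two correlated Erdős–Rényi graphs before all of it can be computed efficiently. Let $\Pi^*$ be the hidden permutation matrix. A *hint* is any real $n\times n$ matrix $X$, and its *strength* is $\langle X,\Pi^*\rangle/\|X\|_F$. The all-ones matrix has strength $1$, and $\Pi^*$ has strength $\sqrt n$. For every $\varepsilon>0$ we give a polynomial-time algorithm that, with high probability, recovers $\Pi^*$ exactly from *every* hint of strength at least $n^{\varepsilon}$, including hints chosen by an adversary who sees the graphs. For example, any permutation with $n^{1/2+\varepsilon}$ correct entries can be fully corrected; earlier guarantees for data-dependent permutations needed most entries to be correct. The result holds from constant edge density down to the information-theoretic threshold. It allows any constant correlation, and even correlation decaying as a small power of the average degree.

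We use it to prove a search-to-decision reduction: any efficient test between two correlations that differ by $n^{-\varepsilon}$ yields an efficient exact matching algorithm. Consequently, exact recovery, very weak recovery and accurate testing of the correlation have the same computational threshold. At polynomial average degree, detection is easy for some polynomially small correlation if and only if exact recovery is. No hardness conjecture is assumed.

## 1 Introduction

Graph matching asks for the hidden vertex correspondence between two noisy copies of one network. It is the basic step in de-anonymizing social networks and in aligning biological ones. In the standard model [PG], each copy keeps every edge of a parent graph $\mathcal G(n,p)$ with probability $s$. The copies then have edge density $q=ps$ and edge correlation $\rho=s(1-p)/(1-ps)$. For sparse graphs, exact recovery becomes information-theoretically possible when $nps^2-\log n\to\infty$ [CK].

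Known efficient algorithms need more. Without side information, polynomial time is achieved when $\rho^2$ exceeds Otter's constant $0.338\ldots$ [MWXY, CWY], and for every constant $\rho$ when $nq\ge n^{\Omega(1)}$ [DL]. Two regimes remain: $nq=n^{o(1)}$ below Otter's constant, and $\rho\to0$. Low-degree lower bounds suggest that both are hard [DDL, Li].

In these regimes one relies on *seeds*, which are proposed vertex pairs. For constant $s$ and $np=n^{o(1)}$, a random set of $n^{\varepsilon}$ seeds suffices if all of them are correct [MX]. Incorrect seeds were allowed in [KHG, LS] and by Yu, Xu and Lin [YXL], whose paper is our starting point. There the seeds form a random permutation. At some densities $O(\sqrt{n\log n})$ correct entries suffice, but at polylogarithmic degree the guarantees require $n/\mathrm{polylog}(n)$ of them.

These analyses assume that the seeds are independent of the graphs. As [YXL] point out, the motivating case is different: the seeds are produced by another algorithm that has seen the graphs. One therefore wants a guarantee for all seeds at once. The guarantees of this kind known to us need an error-free partial matching, or a permutation that is correct on most vertices [BCLSS, DMWX, MRT, MWXY]; see [ABT] for the Gaussian model.

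This gap raises two questions about the seedless problem itself. Is there a phase in which efficient algorithms match, say, $n^{0.9}$ vertices but cannot match all of them? Can testing for correlation be much easier than finding the matching? Recovery algorithms can be turned into tests, as in [Li], but we know of no reduction in the other direction for this model. For planted clique such reductions are known [AAKMRX, HiS].

In this paper we address these questions through one amplification theorem. It applies under the condition

$$
q\le\tfrac12,\qquad nps^2-\log n\to\infty,\qquad \rho\ge (nq)^{-\delta}, \tag{1}
$$

where $\delta>0$ depends only on $\varepsilon$. This includes every constant correlation above the information-theoretic threshold, and a range of vanishing correlations. Under (1), exact recovery takes polynomial time given any one of the following, however it was chosen:

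- a permutation with $n^{1/2+\varepsilon}$ correct entries;
- a set of $n^{2\varepsilon}$ correct seeds;
- a list of $n^{2-2\varepsilon}$ pairs that contains all true pairs;
- a matrix $X$ with $\|X-\Pi^*\|_F^2\le n-n^{2\varepsilon}$. For comparison, the constant matrix with entries $1/n$ has squared error $n-1$.

We then show that any test between two nearby correlations supplies such a hint. This gives a reduction from search to decision.

Our running times are polynomials of large degree, depending on $\varepsilon$. The results concern complexity, and do not replace the fast algorithms of [YXL] where those apply.

### 1.1 Key Ideas and Analysis Techniques

A hint can be rounded to a list of $M$ pairs containing $k\gg\sqrt M$ true pairs. If the fake pairs were random, they would contribute fluctuations of order $\sqrt M$ to a witness count. We make an arbitrary list behave in this way by guessing a constant number of true pairs, called *anchors*, and filtering the list through them. The analysis fixes the graphs and the list, and takes only the anchors to be random.

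In sparse graphs, we keep a pair when both of its vertices lie in large balls around the anchors. A true pair survives with probability roughly $\theta$, and a pair of distant vertices with probability roughly $\theta^2$. Since $k\gg\sqrt M$, we can arrange both $k\theta\gg M\theta^2$ and $k\theta\gg1$. In dense graphs ball sizes cannot be tuned finely enough, so we use signed weights instead.

For the search-to-decision reduction, we smooth the test with noise and consider its mixed second differences, with one edge taken from each graph. These form a matrix of small Frobenius norm. Up to a controlled error, its sum along the hidden matching is proportional to the derivative of the acceptance probability in the noise level. A sharp test therefore gives a strong hint. This hint depends on the graphs, so the uniform guarantee is essential.

Several ingredients have precedents. Decoding from a few guessed values goes back to Goldreich and Levin [GL]. Multiplying the neighborhood vectors of guessed vertices to defeat an adversary appears in work on semirandom planted clique [BBKS]. Witnesses in large balls are from [MX], and centered self-avoiding path sums are used in [HoS]. Our cleanup adapts core alignment [CKMP] and percolation matching [YG]. Noise operators are applied to black-box tests in [NR].

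## 2 Model

Draw $G_0\sim\mathcal G(n,p)$ on $[n]$. Form $G_1$ and $G_2$ by keeping each edge with probability $s$, independently for the two graphs. Relabel $G_2$ by a uniform permutation $\pi^*$, whose matrix is $\Pi^*$. Every $q\in(0,\frac12]$ and $\rho\in[0,1]$ arises in this way, with $s=q+\rho(1-q)\ge\rho$. We fix $q$ and write $\mathbb P_\rho$ for the law, so the graphs are independent under $\mathbb P_0$. The parameters are known to all algorithms.

A pair $(u,v)$ is *true* if $v=\pi^*(u)$, and *fake* otherwise. The strength of $X\in\mathbb R^{n\times n}$ is

$$
\operatorname{str}(X)=\frac{\sum_u X(u,\pi^*(u))}{\|X\|_F},\qquad \operatorname{str}(0)=0 .
$$

We identify a list $L\subseteq[n]^2$ with its indicator matrix. A list with $k$ true pairs has strength $k/\sqrt{|L|}$.

*Applying $\tau$-noise* means keeping each edge indicator of each graph with probability $\tau$, and otherwise resampling it from $\mathrm{Bern}(q)$. This maps $\mathbb P_\rho$ to $\mathbb P_{\tau^2\rho}$ and preserves $\pi^*$.

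**Notation.** In the analysis we relabel $G_2$ so that $\pi^*$ is the identity. We put $\lambda=nps^2$ and $H=G_1\cap G_2\sim\mathcal G(n,\lambda/n)$. "With high probability" (w.h.p.) means with probability $1-o(1)$. Implicit constants may depend on $\varepsilon$, and $n$ is always sufficiently large.

## 3 Algorithm Description

Given $\varepsilon$, fix

$$
g=\max\{200,\lceil 34/\varepsilon\rceil\},\qquad \gamma=1/g,\qquad \eta=\gamma^3/24,\qquad a=\eta/100 .
$$

The constant $\delta\le a$ is chosen last. To *guess* an object means to try all of its polynomially many values. A guess is discarded if some step is undefined or the result is not a permutation.

**Algorithm 1 (amplification).** The input is $(G_1,G_2,X)$.

1. For each $m\le n^2$, let $L$ be the set of positions of the $m$ largest entries of $X$. Run Algorithm 2 on $L$ if $nq\le n^a$, and Algorithm 3 otherwise.
2. Among all permutations produced, output one that aligns the most edges.

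For sparse graphs, put $\Delta=10np$ and $t(x)=\lfloor x\log n/\log\Delta\rfloor$ for $x\in[0,1]$. Note that $t(x)+t(y)\le t(x+y)$. Let $N^F_x(S)$ be the set of vertices within distance $t(x)$ of $S$ in the graph $F$. We write $N^1_x$ and $N^2_x$ when $F$ is $G_1$ and $G_2$. The *blow-up* of a list is

$$
L^{+x}=\bigcup_{(u,v)\in L}N^1_x(u)\times N^2_x(v).
$$

**Algorithm 2 (sparse graphs).** Here $r=g-9$.

1. *Spread.* Guess the number $k$ of true pairs in $L$. Define $x$ by $n^x=n^{1+8\gamma}/k$, and set $L_1=L^{+x}$.
2. *Filter.* Guess $4g$ groups of anchors. A group is a tuple $\mathbf w=((w_b,w_b'))_{b\le r}$ of pairs. A pair $(u,v)$ *survives* $\mathbf w$ if $u\in N^1_{1-\gamma}(w_b)$ and $v\in N^2_{1-\gamma}(w'_b)$ for all $b$. Let $W_{\mathbf w}(i,j)$ count the surviving pairs of $L_1$ in $N^1_{1-6\gamma}(i)\times N^2_{1-6\gamma}(j)$. Let $L_2$ consist of the pairs $(i,j)$ with $W_{\mathbf w}(i,j)\ge n^{5\gamma/2}$ for all $4g$ groups.
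3. *Prune.* Start from $L_2^{+3\gamma}$. Call $(u,v)$ *supported* if the current list contains five pairs $(u_b,v_b)$, where the $u_b$ are distinct $G_1$-neighbors of $u$ and the $v_b$ are distinct $G_2$-neighbors of $v$. Delete unsupported pairs until none is left, and declare the remaining pairs matched.
4. *Complete.* A *witness* for $(i,j)$ is a matched pair $(u,v)$ with $ui\in G_1$ and $vj\in G_2$. While some pair of unmatched vertices has three witnesses, match it. Finally, match simultaneously all pairs of unmatched vertices that have a witness.

For dense graphs, put $\ell=\lceil 6/a\rceil$, $c=a/13$, $h=\lceil16/c\rceil$ and $\sigma=\rho^\ell$. Let $\chi_e=(\mathbf 1\{e\in G_1\}-q)/\sqrt{q(1-q)}$, and define

$$
P(u,w)=n^{-(\ell-1)/2}\sum_{\Gamma}\prod_{e\in\Gamma}\chi_e .
$$

The sum is over self-avoiding paths $\Gamma$ of length $\ell$ from $u$ to $w$ in the complete graph. Define $Q$ from $G_2$ in the same way. Both matrices are symmetric with zero diagonal.

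**Algorithm 3 (dense graphs).** Here $r=\lceil 2h/c\rceil$ and $\vartheta=\sigma^{r+1}/8$.

1. Perform the following round twice. Guess the number $k$ of true pairs in $L$ and anchors $(w_b,w'_b)_{b\le r}$. Compute
$$
Y(i,j)=\frac1k\sum_{(u,v)\in L}P(u,i)Q(v,j)\prod_{b=1}^rP(u,w_b)Q(v,w'_b),
$$
and replace $L$ by $\{(i,j):Y(i,j)\ge2\vartheta\}$.
2. Match $i$ to $j$ when $\frac1n\sum_{(u,v)\in L}P(u,i)Q(v,j)\ge\sigma/2$.

For fixed $\varepsilon$, all three algorithms run in polynomial time.

## 4 Main Results

**Theorem 1 (amplification).** *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds under (1). With high probability over $(G_1,G_2,\pi^*)$, Algorithm 1 outputs $\pi^*$ for every $X$ with $\operatorname{str}(X)\ge n^{\varepsilon}$.*

The first three examples in the introduction have strength $n^\varepsilon$ by definition. The fourth has strength at least $n^\varepsilon$ because

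$$
\|X-\Pi^*\|_F^2=n-2\operatorname{str}(X)\|X\|_F+\|X\|_F^2\ge n-\max\{\operatorname{str}(X),0\}^2 .
$$

Strength $1$ is available for free, so a version with $\varepsilon=0$ would solve the seedless problem in its conjecturally hard regimes. The condition $nps^2-\log n\to\infty$ cannot be dropped, even if a random half of $\pi^*$ is revealed [MX].

**Theorem 2 (search to decision).** *For every $\varepsilon>0$ there are $\delta\in(0,\varepsilon)$ and a randomized polynomial-time oracle algorithm with the following property. Assume (1), and let*

$$
0\le\rho_0<\rho_1\le(1-n^{-\delta})\rho,\qquad \rho_1-\rho_0\le n^{-\varepsilon}.
$$

*Let $\mathcal T$ be any test, possibly randomized, with $\mathbb P_{\rho_1}\{\mathcal T=1\}-\mathbb P_{\rho_0}\{\mathcal T=1\}\ge\alpha$. Given $(G_1,G_2)\sim\mathbb P_\rho$ and oracle access to $\mathcal T$, the algorithm outputs $\pi^*$ with probability at least $\alpha-o(1)$.*

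Call a task *easy* if some randomized polynomial-time algorithm performs it w.h.p., without seeds.

**Corollary 1 (one computational threshold).** *Let $q\le\frac12$ and $nq/\log n\to\infty$. Fix $\varepsilon\in(0,\frac12)$ and $\rho\in(0,1]$, and consider the following tasks:*

1. *recover $\pi^*$ under $\mathbb P_\rho$;*
2. *output a permutation with $n^{1/2+\varepsilon}$ correct entries under $\mathbb P_\rho$;*
3. *output $X$ with $\|X-\Pi^*\|_F^2\le n-n^{\varepsilon}$ under $\mathbb P_\rho$;*
4. *distinguish $\mathbb P_\rho$ from $\mathbb P_{\rho-n^{-\varepsilon}}$.*

*If one of tasks 1–3 is easy, then all four are easy. If task 4 is easy, then all four are easy at every larger constant correlation.*

**Corollary 2 (detection and recovery).** *Let $q\le\frac12$ and $nq\ge n^{\beta}$ for a constant $\beta>0$. The following are equivalent:*

1. *for some $\varepsilon>0$, it is easy to distinguish $\mathbb P_{n^{-\varepsilon}}$ from a pair of independent graphs;*
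2. *for some $\varepsilon>0$, it is easy to recover $\pi^*$ under $\mathbb P_{n^{-\varepsilon}}$.*

## 5 Analysis

### 5.1 Intuition and Proof of Theorem 1

By Lemma 8 in Appendix A, w.h.p. $\pi^*$ aligns strictly more edges than any other permutation. Wrong guesses are therefore harmless, and we only need one sequence of guesses that produces $\pi^*$. We first pass from matrices to lists.

**Lemma 1.** *If $\operatorname{str}(X)\ge n^\varepsilon$, then some list in Step 1 of Algorithm 1 has strength at least $n^{17\gamma}$.*

*Proof.* Let $x_1\ge\dots\ge x_{n^2}$ be the positive parts of the entries of $X$, and put $x_{n^2+1}=0$. Let $k_m$ count the true pairs in the $m$-th list, and let $K=\max_m k_m/\sqrt m$. Summation by parts and Cauchy–Schwarz give

$$
\operatorname{tr}X\le\sum_m(x_m-x_{m+1})k_m\le K\sum_m x_m(\sqrt m-\sqrt{m-1})\le K\|X\|_F\sqrt{1+2\log n}.
$$

Hence $K\ge n^{\varepsilon/2}\ge n^{17\gamma}$. ∎

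From now on, $L$ is this list and $k$ is its number of true pairs. Then

$$
k\ge k^2/|L|\ge n^{34\gamma}. \tag{2}
$$

#### 5.1.1 Sparse Graphs

Assume $nq\le n^a$. We use only the following properties of the graphs, proved in Appendix B.1. Part (c) is the main one: it says that large balls around separated vertices overlap little more than independent random sets would. Call a vertex *light* if its degree in $H$ is at most $11$.

**Lemma 2.** *With high probability, $H$ is connected and the following hold for all vertices $u,v$ and all $x\in[0,1]$.*

*(a) $|N^{G_0}_x(u)|\le n^x$.*

*(b) $|N^H_x(u)|\ge n^{x-\eta}$. Moreover, $n-|N_x^H(S)|\le n^{2-x+\eta}/|S|$ for every nonempty $S$.*

*(c) Let $F,F'$ be spanning subgraphs of $G_0$, and let $0<y\le\frac12$. If $N^F_y(u)\cap N^{F'}_y(v)=\emptyset$, then $|N^F_{1-y}(u)\cap N^{F'}_{1-y}(v)|\le n^{1-2y+\eta}$.*

*(d) No two vertices are joined in $G_0$ by three distinct paths of length at most $t(1/10)$.*

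*(e) Every set of $m\le n/\lambda^2$ vertices spans at most $3m$ edges of $H$. There are at most $\sqrt n$ light vertices, and no two of them are within distance $2$ in $G_0$.*

Fix graphs with these properties. Call $(u,v)$ *$y$-linked* if $N^1_y(u)\cap N^2_y(v)\neq\emptyset$. Filtering keeps many true pairs and removes every pair that is not linked.

**Lemma 3.** *For some choice of guesses, $L_2$ contains at least $n^{1-\gamma}$ true pairs, and all its pairs are $5\gamma$-linked.*

*Proof.* Guess $k$ correctly; then $x\in[0,1]$ by (2). Let $U=\{u:(u,u)\in L_1\}$. This set contains $N_x^H(S)$, where $S=\{u:(u,u)\in L\}$. By (a), (b) and (2),

$$
|L_1|\le|L|n^{2x}\le n^{2-18\gamma},\qquad n-|U|\le n^{1-7\gamma}.
$$

Consider one group with $w_b=w'_b$, where $w_1,\dots,w_r$ are independent and uniform. A pair $(u,v)$ survives with probability $(|N^1_{1-\gamma}(u)\cap N^2_{1-\gamma}(v)|/n)^r$. By (a), this is at most $n^{-\gamma r}=n^{-1+9\gamma}$. If the pair is not $\gamma$-linked, then by (c) it is at most $n^{-2+18\gamma+r\eta}$.

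*Unlinked pairs.* Suppose $(i,j)$ is not $5\gamma$-linked. The pairs of $L_1$ that are not $\gamma$-linked contribute at most $n^{r\eta}\le n^\gamma$ to $\mathbb E W_{\mathbf w}(i,j)$.

Now take a $\gamma$-linked pair $(u,v)\in N^1_{1-6\gamma}(i)\times N^2_{1-6\gamma}(j)$. Any $z\in N^1_\gamma(u)\cap N^2_\gamma(v)$ lies in $N^1_{1-5\gamma}(i)\cap N^2_{1-5\gamma}(j)$. By (c), there are at most $n^{1-10\gamma+\eta}$ such vertices $z$. By (a), each accounts for at most $n^{2\gamma}$ pairs. These pairs therefore contribute at most $n^{\gamma+\eta}$. Markov's inequality gives

$$
\mathbb P\{W_{\mathbf w}(i,j)\ge n^{5\gamma/2}\}\le n^{-\gamma}. \tag{3}
$$

*True pairs.* Fix $i$ and put $U_i=U\cap N^H_{1-6\gamma}(i)$. By (b), $|U_i|\ge\frac12n^{1-6\gamma-\eta}$. Hence

$$
\mu:=|U_i|n^{-\gamma r}\ge\tfrac12n^{3\gamma-\eta}\ge n^{2\gamma}.
$$

Let $Z$ count the $u\in U_i$ for which $N^H_{1-\gamma}(u)$ contains every $w_b$. Then $W_{\mathbf w}(i,i)\ge Z$, and (b) gives $\mathbb EZ\ge\mu n^{-r\eta}\ge 2n^{5\gamma/2}$.

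For each $u$, at most $n^{2\gamma}$ vertices $u'$ satisfy $N^H_\gamma(u)\cap N^H_\gamma(u')\ne\emptyset$. Applying (c) with $F=F'=H$ to all other $u'$ gives

$$
\mathbb EZ^2\le\mu n^{2\gamma}+\mu^2n^{r\eta}\le2\mu^2n^{r\eta}.
$$

By the Paley–Zygmund inequality,

$$
\mathbb P\{W_{\mathbf w}(i,i)\ge n^{5\gamma/2}\}\ge\tfrac18n^{-3r\eta}\ge n^{-3g\eta}. \tag{4}
$$

*Repetition.* Take the $4g$ groups independently. By (3), with probability at least $1-n^2\cdot n^{-4}$, all pairs in $L_2$ are $5\gamma$-linked. By (4), the expected number of true pairs in $L_2$ is at least $n^{1-12g^2\eta}=n^{1-\gamma/2}$. The exceptional event contributes at most $1/n$ to this expectation. So some outcome has both required properties. ∎

The remaining fake pairs consist of nearby vertices. They cannot support one another, because $G_0$ has too few short cycles.

**Lemma 4.** *If $L_2$ is as in Lemma 3, then Steps 3 and 4 of Algorithm 2 produce $\pi^*$.*

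*Proof.* In every pair of $L_2^{+3\gamma}$, the two vertices are at $G_0$-distance at most $t(16\gamma)$. This is at most $t(1/10)-2$, since $\gamma\le1/200$ and $\Delta=10nq/s\le n^{3a}$. By (b), the list $L_2^{+3\gamma}$ misses at most $n^{1-\gamma}$ true pairs.

*Pruning removes every fake pair.* Suppose not. Take a remaining fake pair $(u,v)$ whose $G_0$-distance $D$ is largest. Each of its five supporting pairs $(u_b,v_b)$ is joined by a path $\Gamma_b$ of length at most $D$.

We claim that for each $b$, some path from $u$ to $v$ of length at most $D+2$ has second vertex $u_b$ or penultimate vertex $v_b$. If $u_b=v$ or $v_b=u$, the edge $uv$ is such a path. Otherwise neither $u$ nor $v$ is an endpoint of $\Gamma_b$. Then $\Gamma_b$ cannot contain both, since it would have length at least $D+2$. By symmetry, assume that it avoids $u$. Start with the edge $uu_b$, follow $\Gamma_b$ and then the edge $v_bv$, and stop at the first visit to $v$. This proves the claim.

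One path serves at most two indices $b$. So there are three distinct paths, contradicting (d).

*Pruning keeps most true pairs.* Put $m=\lceil2n^{1-\gamma}\rceil$. Remove from $H$ the light vertices and the vertices whose true pair is missing; there are at most $m$ of these. Then repeatedly remove a vertex with at most four remaining neighbors. Each such vertex has at least eight neighbors that were removed earlier. If $m$ further vertices were removed, a set of at most $2m\le n/\lambda^2$ vertices would span at least $8m$ edges, contradicting (e). Thus at least $n-2m$ vertices remain. They induce a subgraph of $H$ with minimum degree at least five, so their true pairs are never deleted.

*Completion.* While all matched pairs are true, (d) shows that no fake pair of unmatched vertices has three witnesses. So the first phase of Step 4 makes no error.

Let $S$ be the set of non-light vertices left unmatched by this phase. A vertex of $S$ has at most two matched neighbors in $H$. By (e), it has at most one light neighbor. Hence it has at least nine neighbors in $S$. Since $|S|\le 2m$, (e) forces $S=\emptyset$.

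Only light vertices remain. Each has a neighbor in $H$, and that neighbor is not light, so it is matched. Thus every remaining true pair has a witness. By (e), no remaining fake pair has one. ∎

#### 5.1.2 Dense Graphs

Assume $nq>n^a$, and put $\Lambda=n^\delta$, so that $\sigma\ge\Lambda^{-\ell}$. The exponents hidden in $\Lambda^{O(1)}$ depend only on $\varepsilon$. We choose $\delta$ so small that each of the finitely many such factors below is at most $n^{c/10}$.

Write $\langle\phi,\psi\rangle=\frac1n\sum_w\phi(w)\psi(w)$, and let $P_u,Q_u$ denote rows. The next lemma says that these rows have the joint moments of Gaussian variables. It is proved in Appendix B.2.

**Lemma 5.** *With high probability, all entries of $P$ and $Q$ have absolute value at most $\Lambda$, and the following holds. For all $t\le4h$, all vertices $u_1,\dots,u_t$ and all choices $M^1,\dots,M^t\in\{P,Q\}$,*

$$
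\Big|\frac1n\sum_w\prod_{b=1}^tM^b(u_b,w)-\sum_{\mathcal P}\prod_{\{b,b'\}\in\mathcal P}C_{bb'}\Big|\le n^{-c}. \tag{5}
$$

*Here $\mathcal P$ ranges over the pairings of $[t]$. If $u_b\neq u_{b'}$, then $C_{bb'}=0$. If $u_b=u_{b'}$, then $C_{bb'}=1$ when the two factors come from the same graph, and $C_{bb'}=\sigma$ otherwise.*

In particular, the average in (5) has absolute value at most $n^{-c}$ whenever some vertex occurs exactly once. Fix graphs satisfying Lemma 5. We show that suitable anchors cancel the contribution of all fake pairs.

**Lemma 6.** *Let $L$ be any list of strength at least $n^{c/2}$. Put $U=\{u:(u,u)\in L\}$ and $k=|U|$. For some anchors there are weights $y_u$ with $|y_u|\le\Lambda^{2r}$ and $\bar y:=\frac1k\sum_{u\in U}y_u\ge\sigma^r/2$ such that, for all $i,j$,*

$$
|Y(i,j)-V(i,j)|<\vartheta,\qquad\text{where}\quad V(i,j)=\frac1k\sum_{u\in U}y_uP(u,i)Q(u,j).
$$

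*Proof.* Take $w_b=w'_b$ independent and uniform, and put $y_u=\prod_bP(u,w_b)Q(u,w_b)$. By (5), $\mathbb E\bar y=(1+o(1))\sigma^r$. Since $|\bar y|\le\Lambda^{2r}$, we have $\bar y\ge\sigma^r/2$ with probability at least $\Lambda^{-O(1)}\ge1/n$.

Fix $i,j$. The quantity $S=k(Y(i,j)-V(i,j))$ is a sum over the fake pairs of $L$. Expand $\mathbb ES^{2h}$ over $2h$-tuples of fake pairs. Suppose some vertex occurs exactly once among the $4h$ vertices of a tuple. By (5) and the independence of the anchors, its term has absolute value at most $\Lambda^{4h}n^{-cr}\le\Lambda^{4h}|L|^{-h}$.

There are $O(|L|^h)$ other tuples, by the entropy argument of [FK]. Indeed, fix the pattern of equalities among the vertices, and take a uniform tuple with that pattern. Fake pairs have distinct coordinates, so every vertex belongs to at least two of the $2h$ pairs. By Shearer's inequality, the entropy of the tuple is at most half the sum of the entropies of its pairs. This is at most $h\log|L|$.

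Each of these other terms has absolute value at most $\Lambda^{4h(r+1)}$. Hence $\mathbb ES^{2h}=O(|L|^h\Lambda^{4h(r+1)})$, and

$$
\mathbb P\{|S|>n^{c/4}\sqrt{|L|}\}=O\big(\Lambda^{4h(r+1)}n^{-ch/2}\big)=O(n^{-4}).
$$

A union bound over $i,j$ costs $O(n^{-2})$. So some anchors satisfy both $\bar y\ge\sigma^r/2$ and $\max|Y-V|\le n^{-c/4}<\vartheta$. ∎

With these anchors, $\sigma\bar y\ge4\vartheta$. The new list contains every pair with $V\ge3\vartheta$, and no pair with $V\le\vartheta$.

*First round.* By (2), Lemma 6 applies and $k\ge n^{2c}$. By (5),

$$
\frac1n\sum_iV(i,i)\ge\sigma\bar y-\Lambda^{2r}n^{-c}\ge\tfrac72\vartheta,
$$

$$
\frac1{n^2}\sum_{i,j}V(i,j)^2=\frac1{k^2}\sum_{u,u'\in U}y_uy_{u'}\langle P_u,P_{u'}\rangle\langle Q_u,Q_{u'}\rangle\le\Lambda^{4r}\Big(\frac4k+n^{-2c}\Big).
$$

Since $|V|\le\Lambda^{2r+2}$, the first bound shows that the new list has at least $n\Lambda^{-O(1)}$ true pairs. The second shows that it has at most $n^{2-2c}\Lambda^{O(1)}$ pairs. Its strength is therefore at least $n^{c/2}$.

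*Second round.* Apply Lemma 6 to the new list, for which $k\ge n\Lambda^{-O(1)}$. Define

$$
\psi(u)=\frac nk\,y_u\mathbf 1\{u\in U\},\qquad \phi_{ij}(u)=P(u,i)Q(u,j)-\sigma\mathbf 1\{i=j\}.
$$

Both functions are bounded by $\Lambda^{O(1)}$, and

$$
V(i,j)=\sigma\bar y\,\mathbf 1\{i=j\}+\langle\psi,\phi_{ij}\rangle .
$$

By (5) and the symmetry of $P$ and $Q$, we have $|\langle\phi_{ij},\phi_{i'j'}\rangle|\le3n^{-c}$ whenever $\{i,j\}\ne\{i',j'\}$.

Suppose $z$ pairs with distinct underlying sets satisfy $|\langle\psi,\phi_{ij}\rangle|\ge\vartheta$. Sum the corresponding $\phi_{ij}$ with suitable signs and apply Cauchy–Schwarz. This gives

$$
z^2\vartheta^2\le\Lambda^{O(1)}(z+z^2n^{-c}),
$$

so $z\le\Lambda^{O(1)}$. After the second round, the list thus differs from the set of all true pairs in at most $\Lambda^{O(1)}$ places.

*Last step.* For every $i,j$, the statistic in Step 2 of Algorithm 3 is now within $\Lambda^{O(1)}/n$ of $\langle P_i,Q_j\rangle$. By (5), it equals $\sigma\mathbf 1\{i=j\}+o(\sigma)$. Hence Algorithm 3 produces $\pi^*$.

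The events in Lemmas 2, 5 and 8 do not involve $X$. This completes the proof of Theorem 1. ∎

### 5.2 Intuition and Proof of Theorem 2

Adding an edge to each graph raises their correlation only if the two edges correspond. A test that is sensitive to the correlation should therefore reveal something about which edges correspond.

Let $x$ denote the observed pair of graphs, and let $y$ be obtained from $x$ by $\tau$-noise. Let $f(y)\in[0,1]$ be the acceptance probability of $\mathcal T$. For potential edges $e,e'$, put

$$
\partial_{e,e'}f=f^{11}-f^{10}-f^{01}+f^{00},
$$

where the superscripts fix the indicator of $e$ in the first graph and of $e'$ in the second. Define

$$
F_\tau(x)=\mathbb E[f(y)\mid x],\qquad J_\tau(e,e')=q(1-q)\,\mathbb E[\partial_{e,e'}f(y)\mid x].
$$

The matrix $J_\tau$ can be estimated without knowing $\pi^*$. Its trace, which in the original labels is $\sum_eJ_\tau(e,\pi^*(e))$, is controlled by the following lemma. The proof is in Appendix C.

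**Lemma 7.** *Let $0\le\tau<1$ and $\kappa=1-\tau$. Then $\|J_\tau\|_F\le1/\kappa$ for every $x$. Moreover,*

$$
\frac{d}{d\tau}F_\tau(x)=2\tau\rho\operatorname{tr}J_\tau+R_\tau(x),\qquad\text{with}\quad \big(\mathbb E_\rho R_\tau^2\big)^{1/2}\le12/\kappa^3 .
$$

*Proof of Theorem 2.* Choose $\delta\le\varepsilon/100$ small enough for Theorem 1 with $\varepsilon/12$ in place of $\varepsilon$. Put $\tau_i=\sqrt{\rho_i/\rho}$. Then

$$
1-\tau_1\ge\tfrac12n^{-\delta},\qquad \tau_1-\tau_0\le\sqrt{(\rho_1-\rho_0)/\rho}\le n^{-\varepsilon/3}.
$$

*A hint on edges.* The variable $F_{\tau_1}-F_{\tau_0}$ is at most $1$ and has mean at least $\alpha$. So it is at least $n^{-\varepsilon/8}$ with probability at least $\alpha-o(1)$. By Lemma 7,

$$
\mathbb E\int_{\tau_0}^{\tau_1}|R_\tau|\,d\tau\le96\,n^{3\delta-\varepsilon/3}=o(n^{-\varepsilon/8}).
$$

Integrate the identity in Lemma 7 over $[\tau_0,\tau_1]$. With probability at least $\alpha-o(1)$, some $\tau$ in this interval satisfies

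$$
\operatorname{tr}J_\tau\ge\tfrac14n^{5\varepsilon/24},\qquad \|J_\tau\|_F\le2n^\delta .
$$

Changing $\tau$ by $n^{-5}$ changes the law of $y$ by at most $n^{-3}$ in total variation. The algorithm therefore uses a grid of spacing $n^{-5}$. At each grid point it estimates every entry of $J_\tau$ to within $n^{-2}$ by sampling. By Hoeffding's inequality, polynomially many calls to $\mathcal T$ achieve this w.h.p. The resulting errors in trace and Frobenius norm are $O(1)$. So one of the estimates $\hat J$ satisfies

$$
\operatorname{tr}\hat J\ge n^{\varepsilon/6}\|\hat J\|_F>0 .
$$

*A hint on vertices.* For each pair $(u,v)$, define

$$
Z^{u,v}(i,j)=\hat J(\{u,i\},\{v,j\}),\qquad X(u,v)=\|Z^{u,v}\|_F,
$$

where $Z^{u,v}(i,j)=0$ if $i=u$ or $j=v$. Then $\|X\|_F=2\|\hat J\|_F$ and $\sum_u\operatorname{tr}Z^{u,u}=2\operatorname{tr}\hat J$.

Suppose every $Z^{u,u}$ has strength below $n^{\varepsilon/12}$. Then $2\operatorname{tr}\hat J\le n^{\varepsilon/12}\operatorname{tr}X$, and so $\operatorname{str}(X)\ge n^{\varepsilon/12}$. In either case, one of the matrices $Z^{u,v}$ and $X$ has strength at least $n^{\varepsilon/12}$.

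Run Algorithm 1 on all these matrices, for all grid points, and return the permutation that aligns the most edges. By Theorem 1 and Lemma 8, it is $\pi^*$ with probability at least $\alpha-o(1)$. ∎

### 5.3 Proofs of the Corollaries

Put $N=\binom n2$. Under $\mathbb P_\rho$, the number of edges aligned by $\pi^*$ has mean $Nq^2+N\rho q(1-q)$ and variance at most $Nq$.

*Proof of Corollary 1.* Condition (1) holds for every $\delta>0$. Exact recovery solves tasks 2 and 3, and Theorem 1 gives the converses.

For task 4, run the recovery algorithm for $\mathbb P_\rho$ and count the aligned edges. Under $\mathbb P_\rho$, this count is w.h.p. that of $\pi^*$. Under $\mathbb P_{\rho-n^{-\varepsilon}}$, it is w.h.p. at most that of $\pi^*$, by Lemma 8. The two means differ by at least $Nqn^{-\varepsilon}/2\gg\sqrt{Nq}$, so a threshold separates the hypotheses. The last assertion follows from Theorem 2. ∎

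*Proof of Corollary 2.* Given the test, apply Theorem 2 with $\rho_0=0$, $\rho_1=n^{-\varepsilon}$ and $\rho=n^{-\beta\delta}$.

Conversely, recovery at one correlation gives recovery at every larger one, by applying noise. So we may assume that recovery is easy at $\rho=n^{-\varepsilon}$ with $\varepsilon<\beta/4$. Accept when the output aligns at least $Nq^2+N\rho q/4$ edges. This happens w.h.p. under $\mathbb P_\rho$. Under $\mathbb P_0$, each fixed permutation aligns $\mathrm{Binom}(N,q^2)$ edges. By Bernstein's inequality, the test then accepts with probability at most $n!\,e^{-\Omega(Nq\rho^2)}=o(1)$. ∎

## 6 Conclusion

Under (1), efficient graph matching is all-or-nothing on the polynomial scale. Any estimator whose strength exceeds the trivial value by a power of $n$ can be turned into exact recovery. So can any test that resolves the correlation to polynomial accuracy. To match graphs below Otter's constant, it would thus be enough to find a statistic of strength $n^\varepsilon$. If exact matching there is hard, then so are all these weaker tasks.

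We have not decided which alternative holds. Theorem 2 also needs a polynomially small gap, so it does not cover testing a *constant* correlation against independence. Other open problems are to reduce the running time and to treat partial recovery at bounded degree.

## Appendix A. Preliminary Results

Let $p_{ij}$ be the probability that two corresponding edge indicators equal $(i,j)$, and assume $p_{11}p_{00}>p_{01}p_{10}$. Cullina and Kiyavash [CK, Theorems 1 and 3] prove that some estimator recovers $\pi^*$ w.h.p. under either of the following conditions:

- $np_{11}-\log n\to\infty$, $\;p_{11}+p_{01}+p_{10}=O(1/\log n)$, and $p_{01}p_{10}/(p_{11}p_{00})=O(1/\log^3n)$;
- $n(\sqrt{p_{11}p_{00}}-\sqrt{p_{01}p_{10}})^2-2\log n\to\infty$.

**Lemma 8.** *Under (1) with $\delta\le\frac14$, w.h.p. $\pi^*$ is the unique permutation that aligns the most edges.*

*Proof.* If $nq\le\log^3n$, the first condition holds. Otherwise, since $p_{11}p_{00}-p_{01}p_{10}=\rho q(1-q)$,

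$$
n(\sqrt{p_{11}p_{00}}-\sqrt{p_{01}p_{10}})^2\ge nq\rho^2/16\ge\sqrt{nq}/16,
$$

so the second condition holds. In either case the posterior probability of $\pi^*$ exceeds $\frac12$ w.h.p. The posterior probability of a permutation is a nondecreasing function of the number of edges it aligns, and the lemma follows. ∎

## Appendix B. Postponed Proofs for Theorem 1

### B.1 Proof of Lemma 2

By (1), $\log n\le\lambda\le n^a$ and $np\le n^{2a}$. Also $\Delta\le n^{3a}$ and $s\ge\Delta^{-a}$. The graph $H$ is connected w.h.p. because $\lambda-\log n\to\infty$.

**(a)** By the Chernoff bound, w.h.p. all degrees in $G_0$ are at most $\Delta-1$. A ball of radius $t$ then has at most $\Delta^t$ vertices.

**(b)** Call a set $S$ *thick* if every component of $H[S]$ has at least $32$ vertices. If $S$ is thick and $|S|=m$, then $H[S]$ has a spanning forest with $j\le m/32$ trees. Such a forest is specified by its roots and a parent for each other vertex. So the expected number of thick $m$-sets is at most

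$$
\binom nm\sum_{j\le m/32}\binom mj\Big(\frac{m\lambda}n\Big)^{m-j}\le(2e\lambda)^mn^{m/32}.
$$

For $m\le n/\lambda$, the number of outside neighbors of an $m$-set is binomial with mean at least $\lambda m/2$. It is independent of the edges inside the set, and it falls below $\lambda m/4$ with probability at most $e^{-\lambda m/16}$. Since $n\le e^\lambda$, the union bound is at most $\sum_{m\ge1}(2e\lambda e^{-\lambda/32})^m=o(1)$. So w.h.p. every thick set of size $m\le n/\lambda$ has at least $\lambda m/4$ outside neighbors.

By connectivity, a ball of radius at least $32$ around any nonempty set $S$ is thick. By induction, the $H$-ball of radius $t$ around $S$ has size at least

$$
\min\{|S|(\lambda/4)^{t-32},\,n/\lambda\}. \tag{6}
$$

We have $\lambda/4=\Delta s^2/40\ge\Delta^{1-3a}$, and so $(\lambda/4)^{t(x)}\ge n^{x-6a}$. This proves the first claim.

A fixed set of size $\lceil n/\lambda\rceil$ has more than $n/2$ neighbors except with probability $e^{-\Omega(n)}$. There are $e^{o(n)}$ such sets. So w.h.p. any two sets of size at least $n/\lambda$ are within distance $2$ in $H$.

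Suppose $T=[n]\setminus N^H_x(S)$ is nonempty. Let $t_S$ and $t_T$ be the least radii at which the balls around $S$ and $T$ reach size $n/\lambda$. Then $t(x)\le t_S+t_T+1$. By (6), $|S|(\lambda/4)^{t_S-33}\le n$, and likewise for $T$. Multiplying these bounds gives $|S||T|(\lambda/4)^{t(x)-67}\le n^2$. Hence $|T|\le n^{2-x+73a}/|S|$.

**(c)** Fix $u,v$ and $1\le t\le\log n$. Let $\Gamma_t$ consist of the edges of $G_0$ with an endpoint within distance $t-1$ of $\{u,v\}$. Expose a breadth-first forest from $\{u,v\}$, querying only pairs that lead to undiscovered vertices. Given this forest, the unqueried pairs are independent $\mathrm{Bern}(p)$ variables.

If the forest has degrees at most $\Delta-1$, the number of non-forest edges of $\Gamma_t$ is dominated by a binomial of mean at most $4\Delta^{2t-1}p\le\Delta^{2t}/n$. By the Chernoff bound, w.h.p. for all $u,v,t$,

$$
\text{the cycle rank of }\Gamma_t\text{ is at most }6\Delta^{2t}/n+6\log n. \tag{7}
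$$

The rest of the argument is deterministic. Take a breadth-first tree of $F$ from $u$ and one of $F'$ from $v$. Let $T_t$ and $T'_t$ be their truncations at depth $t$. Their intersection is a forest; let $I_t$ be its vertex set and $c_t$ its number of components. If $I_t\ne\emptyset$, then $T_t\cup T'_t\subseteq\Gamma_t$ is connected, and counting vertices and edges shows that its cycle rank is $c_t-1$. By (7), $c_t=O(\Delta^{2t}/n+\log n)$.

Call a vertex of $I_t$ *fresh* if it is neither in $I_{t-1}$ nor adjacent to $I_{t-1}$ in $G_0$. Consider the path joining two fresh vertices in one component of $T_t\cap T'_t$. Its interior vertices have depth at most $t-1$ in both trees, so they lie in $I_{t-1}$. By freshness, the path has no interior vertex. Thus the fresh vertices of a component are pairwise adjacent in a forest, and there are at most two of them. It follows that

$$
|I_t|\le\Delta|I_{t-1}|+2c_t .
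$$

By hypothesis $I_{t(y)}=\emptyset$. Iterating up to $t^*=t(1-y)$ gives

$$
|I_{t^*}|=O\big(\Delta^{2t^*}/n+\Delta^{t^*-t(y)-1}\log n\big)=O(n^{1-2y}\log n).
$$

**(d)** Put $t=t(1/10)$. Three such paths would give $m\le3t$ vertices spanning at least $m+1$ edges. The expected number of these configurations is at most

$$
\sum_{m\le3t}\Big(\frac{en}m\Big)^m\Big(\frac{emp}2\Big)^{m+1}=O(t^2p\,\Delta^{3t})=o(1).
$$

**(e)** The first claim fails with probability at most

$$
\sum_{1\le m\le n/\lambda^2}\Big(\frac{en}m\Big)^m\Big(\frac{em\lambda}{6n}\Big)^{3m}\le\sum_{m\ge1}\lambda^{-m}=o(1).
$$

Next, $\mathbb P\{\mathrm{Binom}(n-3,\lambda/n)\le11\}=O(\lambda^{11}e^{-\lambda})\le n^{-1+o(1)}$. So the expected number of light vertices is at most $n^{o(1)}$. The expected number of pairs of light vertices within distance $2$ in $G_0$ is at most $n^2(p+np^2)n^{-2+o(1)}=o(1)$. ∎

### B.2 Proof of Lemma 5

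Fix any constant $t$, the vertices $u_b$ and the choices $M^b$. Call the $u_b$ *roots*, and let $T$ be the average in (5).

A *spider* $\omega$ consists of a non-root center $w$ and $t$ *legs*. Leg $b$ is a self-avoiding path of length $\ell$ from $u_b$ to $w$. Let $\chi_\omega$ be the product of the normalized edge variables along the legs, each taken in the appropriate graph. Since $P$ and $Q$ have zero diagonal,

$$
T=n^{-1-t(\ell-1)/2}\sum_\omega\chi_\omega .
$$

We expand $\mathbb E(T-\mathbb ET)^m$, for constant even $m$, over $m$-tuples of spiders. We treat $\mathbb ET$ at the same time, as the case $m=1$ without centering.

*The contribution of one shape.* An $m$-tuple has $N=tm$ legs. Let $m_e$ be the number of legs that contain $e$. If some $m_e=1$, the term vanishes. Otherwise, suppose the union of the legs has $E$ edges and $V$ non-root vertices. Summing over these $E$ edges, put

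$$
D=\sum_e\frac{m_e-2}2=\frac{N\ell}2-E .
$$

Each normalized edge variable has variance $1$ and absolute value at most $q^{-1/2}$. So the expectation of the (centered) product has absolute value at most $2^mq^{-D}$.

The *shape* of a tuple is its pattern of vertex coincidences, including those with roots. There are $O(1)$ shapes, each with at most $n^V$ realizations. Up to a constant, a shape therefore contributes at most

$$
n^{V-m-N(\ell-1)/2}q^{-D}=n^{V-E-m+N/2}(nq)^{-D}. \tag{8}
$$

*A rank bound.* Join two legs if they share an edge with $m_e=2$, and let $C$ be the number of components of this graph on the legs. View the legs as edge vectors over $\mathbb F_2$. In any linear relation among them, the coefficients are constant on each component. So their rank is at least $N-C$.

Let $m'$ be the number of distinct centers. Identify all roots and centers to one vertex. The result is a connected multigraph whose cycle space has dimension $E-V+m'$ and contains every leg. Hence $E-V+m'\ge N-C$.

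Let $N_1$ count the legs in singleton components, and $N_3$ those in components of size at least three. Let $N_*$ count the legs that contain an edge with $m_e\ge3$. Then $C-N/2\le N_1/2-N_3/6$. All edges of a singleton leg have $m_e\ge3$, so

$$
6D\ge\sum_{e:\,m_e\ge3}m_e\ge\max\{\ell N_1,N_*\}.
$$

Since $nq\ge n^a$ and $a\ell\ge6$, we get $(nq)^{-D}\le n^{-N_1/2-aN_*/12}$. Therefore (8) is at most

$$
n^{-(m-m')-N_3/6-aN_*/12}. \tag{9}
$$

*Perfect spiders.* Call a spider in the tuple *perfect* if its legs split into pairs of identical paths and all its edges have $m_e=2$.

Suppose a spider shares its center with no other spider, and none of its legs is counted in $N_3$ or $N_*$. Then each of its legs shares all its edges with a single partner. The partner is the same path, so it has the same root and center, and it belongs to the same spider. Hence the spider is perfect.

The number $z$ of imperfect spiders is thus at most $2(m-m')+N_3+N_*$. So (9) is at most $n^{-az/12}$.

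*The mean.* For $m=1$, imperfect spiders contribute $O(n^{-a/12})$. A pairing $\mathcal P$ that pairs equal roots is realized by $(1-O(1/n))\,n^{1+t(\ell-1)/2}$ perfect spiders. Each has expectation $\prod_{\{b,b'\}\in\mathcal P}C_{bb'}$. So $\mathbb ET$ is within $O(n^{-a/12})$ of the pairing sum in (5).

*Concentration.* A perfect spider is independent of the others in its tuple, so it makes the centered term vanish. Only $z=m$ contributes, and $\mathbb E(T-\mathbb ET)^m=O(n^{-am/12})$. Since $c<a/12$, Markov's inequality with a large constant $m$ and a union bound prove (5).

Finally, the estimate of the mean gives $\mathbb E\sum_{u,w}P(u,w)^t=O(n^2)$ for every fixed even $t$. Taking $t>2/\delta$ shows that $\max|P(u,w)|\le\Lambda$ w.h.p. The same holds for $Q$. ∎

## Appendix C. Postponed Proof for Theorem 2

*Proof of Lemma 7.* Given $x$, the coordinates of $y$ are independent Bernoulli variables. By concavity, each has variance at least $\kappa q(1-q)$. Take coordinate $e$ of the first graph and coordinate $e'$ of the second, with variances $v$ and $v'$. The Fourier coefficient of $f$ on this pair is $\sqrt{vv'}\,\mathbb E[\partial_{e,e'}f\mid x]$. Bessel's inequality and $|f|\le1$ give $\|J_\tau\|_F\le1/\kappa$.

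For the second claim, condition on $\pi^*$ and group the coordinates into corresponding pairs. Each pair in $x$ has a law $\mu$ on $\{0,1\}^2$. Each pair in $y$ has law

$$
\nu_\tau=\tau^2\mu+(1-\tau^2)\nu_0,\qquad \nu_0=\mathrm{Bern}(q)^{\otimes2}.
$$

On one pair, the noise acts as the operator $K:L^2(\nu_\tau)\to L^2(\mu)$ given by

$$
K=\tau^2K_{11}+\tau\kappa(K_{10}+K_{01})+\kappa^2K_{00},
$$

where the subscripts record which indicators are kept. Then $F_\tau=K^{\otimes\binom n2}f$. We need two bounds on $K$.

*The derivative.* Jensen's inequality and the formula for $\nu_\tau$ give $\|\tau K_{11}\|\le1$. They also show that $K_{10}$, $K_{01}$ and $K_{00}$ have norm at most $(1-\tau^2)^{-1/2}$, since each of these channels maps the law $\mu$ to $\nu_0$. So $K'=dK/d\tau$ satisfies $\|K'\|\le6/\kappa$.

*Contraction.* Write $K=(1-\kappa^2)\tilde K+\kappa^2K_{00}$ with $\tilde K$ a Markov kernel. If $\varphi$ has mean zero under $\nu_\tau$, then $K\varphi$ has mean zero under $\mu$. Since $K_{00}\varphi$ is constant and $(1-\kappa^2)\,\mu\tilde K\le\nu_\tau$,

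$$
\|K\varphi\|^2=(1-\kappa^2)^2\operatorname{Var}_\mu(\tilde K\varphi)\le(1-\kappa^2)\|\varphi\|^2 .
$$

So $K$ has norm at most $\theta:=1-\kappa^2/2$ on mean-zero functions.

Now write $K'\varphi=\mathbb E_\mu[K'\varphi]+\mathcal D\varphi$. Then $\|\mathcal D\|\le6/\kappa$, and

$$
\mathbb E_\mu[K'\varphi]=\frac d{d\tau}\mathbb E_{\nu_\tau}\varphi=2\tau\rho\,q(1-q)\big(\varphi(1,1)-\varphi(1,0)-\varphi(0,1)+\varphi(0,0)\big).
$$

The product rule gives the identity in the lemma, with

$$
R_\tau=\sum_e\Big(\mathcal D_e\otimes\bigotimes_{e'\ne e}K_{e'}\Big)f .
$$

Let $f=\sum_Sf_S$ be the Efron–Stein decomposition under the product of the laws $\nu_\tau$. Thus $f_S$ depends only on the coordinate pairs in $S$, and has mean zero in each of them.

The operator $K$ preserves constants and preserves mean zero. The operator $\mathcal D$ annihilates constants and has mean-zero values. So the image of $f_S$ again depends only on $S$ and has mean zero in each coordinate pair of $S$, now under $\mu$. These images are therefore orthogonal. The image of $f_S$ has norm at most

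$$
|S|\,\theta^{|S|-1}\|\mathcal D\|\,\|f_S\|\le\frac{\|\mathcal D\|}{1-\theta}\|f_S\|\le\frac{12}{\kappa^3}\|f_S\| .
$$

Since $\sum_S\|f_S\|^2\le1$, the bound on $R_\tau$ follows. ∎
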